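\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\title[Birational automorphisms of quantum tori]{Birational automorphisms of quantum tori and their Picard representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

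\section{Introduction}

A birational automorphism of $\mathbf{CP}^2$ preserving $\frac{dx\wedge dy}{xy}$ can create only very special curves. Apart from toric ones, they come in chains $\delta^1,\delta^2,\dots$ over points of the toric boundary. Usnich \cite{U} used these chains to represent the group generated by $SL(2,\Z)$ and $(x,y)\mapsto(y,\frac{1+y}{x})$ on a lattice $V$ inside a limit of Picard groups. He also observed that the generators make sense when $xy=qyx$. His conjectures on generators and relations were proved by Blanc \cite{Bl}.

In the quantum case the function field becomes the skew field of fractions $D$ of a quantum torus $A$. There are no points to blow up inside the torus, and the group of inner automorphisms is very large. For two variables, Alev and Dumas \cite{AD} found the automorphisms of a completion of $D$. Artamonov and Cohn \cite{AC} wrote any automorphism of $D$ as a product of elementary ones and a conjugation by a formal series, and Fryer \cite{Fr} showed that such a conjugation need not be inner. Particular noncommutative Cremona maps have been constructed \cite{PV}, but the lack of a general theorem saying what a birational map can do is pointed out in \cite{RSS}. In more variables we have the quantum mutations of \cite{FG}, and we know of no published description of an arbitrary automorphism.

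The main result of this paper is that Usnich's picture holds for \emph{all} automorphisms of $D$, in \emph{every} even dimension, and that the resulting representation loses only the inner automorphisms.

To state it, call a \emph{divisor} of $A$ a simple torsion $A$-module in codimension one. It has an order of vanishing $D^*\to\Z$, with which we identify it. Let $\Div(A)$ be the set of divisors. For a primitive monomial $u$ and $k\geq1$, the $k$-th power of the mutation at $u$ creates one new divisor $\delta_u^k$, which depends on $u$ only modulo $q^{\Z}$. Let $\Lambda$ be the lattice of exponents, and put
$$\cD=\Div(A)\sqcup\{\delta^k_u\},\qquad
V=\ker\Big(\bigoplus\Z\,\delta_u^k\to\Lambda,\quad \delta_u^k\mapsto k\cdot(\text{exponent of }u)\Big).$$

\begin{theorem}
Let $A$ be the standard quantum torus in $2n$ variables over $\C$, where $n\geq1$ and $q$ is not a root of unity.
\begin{enumerate}
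\item Every automorphism of $D$ permutes $\cD$, and it moves only finitely many elements into or out of $\Div(A)$.
\item An automorphism which preserves $\Div(A)$ is the product of an inner and a monomial automorphism.
\item The action on $\cD$ induces a faithful linear representation of $\Out(D)$ on $V$.
\end{enumerate}
\end{theorem}

\begin{corollary}
An automorphism of $D$ is inner if and only if it acts trivially on the abelianization of $D^*$.
\end{corollary}

Thus a quantum torus in $D$ is determined up to conjugation by its divisors, and each of these is already visible after one iterated mutation of $A$. The commutative geometry of such divisors is described in \cite{GHK}. We do not determine the image of $\Out(D)$ in $GL(V)$, and we do not claim that mutations generate.

In the proof, the monomials of a second quantum torus act on fractional ideals of $A$. The growth of this action is measured by finitely many tropical directions with positive integer masses, and we find mutations which decrease the total mass. The idea of these directions is borrowed from Willis's theory of tidy subgroups \cite{W1,W2}. The dimension estimates follow Bernstein's method for holonomic modules \cite{Be,Sa}.

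We begin with mutations, the tropicalization of automorphisms, and divisors. Then we collect what we need about fractional ideals, prove parts (1) and (2), and finally construct the representation. The Appendix contains the version of Willis's theory that we use.

\subsection{Notations}
$\Lambda=\Z^d$ with $d=2n$, and $\pair{\,}{\,}$ is its standard unimodular symplectic form. $\Lambda^*$ is the dual lattice.

$A$ has basis $x^a$, $a\in\Lambda$, with $x^ax^b=q^{\pair ab/2}x^{a+b}$. Automorphisms are $\C$-linear.

The \emph{monomials} are the units $cx^a$ of $A$; such a monomial is \emph{primitive} if $a$ is. A monomial stands for its exponent when it occurs in a pairing, in a linear form or in a subset of $\Lambda$. Thus $uv=q^{\pair uv}vu$.

A \emph{chart} is a subalgebra $\varphi(A)$ with $\varphi\in\Aut(D)$. Everything defined for $A$ is defined for any chart.

\emph{Generic} means outside a countable subset of $\C$.

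Modules are right modules, and their \emph{dimension} is the Gelfand--Kirillov dimension. We use the following standard facts \cite{MP,MR,LS,ASZ}. The ring $A$ is a simple noetherian domain of finite global dimension with $K_0(A)=\Z$. Finitely generated modules have an integer dimension and a multiplicity which is additive in each dimension. The ring $A$ and the quantum polynomial rings are Auslander regular and Cohen--Macaulay. In particular $D/A$ has no nonzero submodule of dimension $\leq d-2$, and $\Ext^1(X,A)\ne0$ if $X$ is finitely generated of dimension $d-1$. Also, over a quantum polynomial ring a finitely generated torsion-free module agrees with its double dual up to codimension two.

\section{Birational automorphisms}

\subsection{Examples}\label{examples}
Automorphisms of $A$ are called \emph{monomial}. Let $u$ be a primitive monomial and $z$ a monomial with $\pair uz=1$, so that $zg(u)=g(q^{-1}u)z$. For $r\in\C(u)^*$ let $\sigma_r\in\Aut(D)$ fix the monomials in $u^\perp$ and send $z$ to $r(u)z$. If $j=\pair uv\geq0$, then
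$$\sigma_r(v)=r(u)\,r(q^{-1}u)\cdots r(q^{1-j}u)\,v .$$
We have $\sigma_r\sigma_{r'}=\sigma_{rr'}$, and $\sigma_r$ is conjugation by $g(u)$ if $r=g(u)/g(q^{-1}u)$. The \emph{mutation} at $u$ is $\mu_u=\sigma_{1+u}$. The product $\mu_{u^{-1}}\mu_u$ sends $z$ to $q^{-1}u\frac{1+u}{1+q^{-1}u}z$. So it is a monomial automorphism fixing $u$, followed by conjugation by $1+u$.

\subsection{Morphism to the piecewise linear group}
For $\rho\in\Lambda^*\otimes\mathbf R$ the formula $v_\rho(\sum c_ax^a)=\min\{\rho(a):c_a\neq0\}$ defines a \emph{monomial valuation} of $D$. For $f\in D^*$ the function $v(f):\rho\mapsto v_\rho(f)$ is continuous and piecewise linear, and it is concave if $f\in A$. If $\rho$ is injective on $\Lambda$, then taking the leading term is a homomorphism $\lt_\rho:D^*\to A^*$.

\begin{lemma}\label{trop}
For every chart $B$ the map $\lt_\rho:B^*\to A^*$ is an isomorphism. All charts have the same monomial valuations.
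\end{lemma}

\begin{proof}
The map fixes scalars, so it preserves commutators and hence the forms. The forms are unimodular, so the map is an isomorphism. Therefore monomials of $B$ with different exponents have different values of $v_\rho$, and $v_\rho$ is monomial for $B$. By continuity this holds for all $\rho$.
\end{proof}

So $\Out(D)$ acts on $\Lambda^*$ by piecewise linear symplectic maps. For $n=1$ this is a morphism to the Thompson group $T$.

\subsection{Divisors}
Let $\cC$ be the quotient of the category of $A$-modules by the modules whose finitely generated submodules have dimension $\leq d-2$. A finitely generated torsion module has finite length in $\cC$. The composition factors of such modules are the \emph{divisors} of $A$.

For a divisor $S$ and $0\ne f\in A$, let $S(f)$ be the multiplicity of $S$ in $A/fA$. This extends to a homomorphism $S:D^*\to\Z$. Since $K_0(A)=\Z$, the localization sequence of $K$-theory shows that
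$$\dv:D^*\to\bigoplus_{S\in\Div(A)}\Z\, S$$
is onto. So a divisor is determined by its homomorphism, and in this way we compare divisors of different charts. Conjugate charts have the same divisors.

Let $\rho_1,\dots,\rho_d$ be a basis of $\Lambda^*$ and $\rho_0=-\rho_1-\dots-\rho_d$. The space of $g\in A$ with $v_{\rho_i}(g)\geq-j_i$ for all $i$ has dimension $\binom{j_0+\dots+j_d+d}{d}$. Filter $A$ by these spaces with all $j_i$ equal, and compute the multiplicity of $A/fA$. We obtain the product formula
\begin{equation}\label{product}
-\sum_{i=0}^d v_{\rho_i}(f)=\sum_{S\in\Div(A)}\mult(S)\,S(f),\qquad f\in D^*,
\end{equation}
where the numbers $\mult(S)>0$ depend on the basis.

\begin{lemma}\label{binomial}
Let $u,w$ be primitive monomials.

(a) $T_u=A/(1+u)A$ is a divisor, and $T_u=T_w$ if and only if $w\in u^{\pm1}q^{\Z}$.

(b) Grade $A$ by $\pair u\cdot$. If $f_0$ is the top component of $0\neq f\in A$, then $T_u(f)\leq T_u(f_0)$.
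\end{lemma}

\begin{proof}
(a) The module $T_u$ is free of rank one over the quantum torus of a complement to $\Z u$. So its proper quotients have dimension $\leq d-2$. Each element of $T_w$ is killed by a product of factors $1+q^iw$, and these factors act injectively on $T_u$ unless $w\in u^{\pm1}q^{\Z}$. Conversely, $1+qu$ is conjugate to $1+u$, and $1+u^{-1}=(1+u)u^{-1}$.

(b) The increasing filtration given by the grading has a noetherian Rees ring. So passing to the associated graded module of a good filtration is an endomorphism of the Grothendieck group of finitely generated torsion modules. It takes $A/fA$ to $A/f_0A$, and it takes a nonzero submodule of $T_u$ to a nonzero submodule of $T_u$.
\end{proof}

For $k\in\Z$ put $\delta_u^k=T_u\circ\mu_u^{-k}$. This is the only divisor of the chart $\mu_u^k(A)$ with a nonzero value on $1+u$. By \S\ref{examples} we have $\delta_{qu}^k=\delta_u^k$ and $\delta_u^{-k}=\delta^k_{u^{-1}}$. Moreover $\delta_u^k(v)=-k\pair uv$ for monomials $v$, and $\delta^k_u(1+cu)$ is $1$ for $c\in q^{\Z}$ and $0$ otherwise. Hence the $\delta_u^k$, with $k\geq1$ and $u$ taken modulo $q^{\Z}$, are distinct and lie outside $\Div(A)$. We call them \emph{exceptional}. We write $\cD(A)$ for $\cD$ when the chart matters.

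\section{Fractional ideals}

In this section $A$ and $B$ are any two charts. The monomials of $B$ are written $cy^p$, $p\in\Lambda$. We fix $S\in\Div(A)$, and we let $\cC_S$ be the quotient of $\cC$ by all the other divisors.

\subsection{Roots}
An \emph{ideal} will be a nonzero finitely generated right $A$-submodule of $D$. We use three sets $\cL$, each with a function $\deg:\cL\to\Z$.
\begin{itemize}
\item[(i)] Ideals, viewed as subobjects of $D$ in $\cC_S$. Here $\deg A=0$, and $\deg L-\deg L'$ is the length of $L/L'$ for $L'\subset L$. Thus $\deg fL=\deg L-S(f)$.
\item[(ii)] Ideals viewed in $\cC$, with the length in $\cC$.
\item[(iii)] Let $\tau$ be a central variable and let $R\subset D[\tau^{\pm1}]$ be the quantum polynomial ring generated by $\tau,x_1\tau,\dots,x_d\tau$, where the $x_i$ are basic monomials of $A$. Take the nonzero finitely generated graded $R$-submodules of $D[\tau^{\pm1}]$, up to codimension two. If the Hilbert series of $L$ is $\chi(s)/(1-s)^{d+1}$, put $\deg L=-\chi'(1)$.
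\end{itemize}
Unless we say otherwise, we are in setting (i).

In each setting $\deg$ is strictly increasing and $\deg(L+L')+\deg(L\cap L')=\deg L+\deg L'$. The group $\Lambda$ acts by $L\mapsto y^pL$, and this shifts $\deg$ by a constant. For a finite nonempty $P\subset\Lambda$ and a primitive $\rho\in\Lambda^*$ put
$$L(P)=\sum_{p\in P}y^pL,\qquad P^N=\{Np:p\in P\},\qquad H_\rho(j)=\sum_{\rho(p)\leq j}y^pL .$$
The next statement is proved in the Appendix.

\begin{proposition}\label{tidy}
(a) The limit $h(P)=\lim\frac1N\deg L(P^N)$ exists and does not depend on $L$. We have $h(P)\leq\deg L(P)-\deg L$.

(b) There are unique integers $m(\rho)\geq0$, indexed by primitive $\rho\in\Lambda^*$ and almost all zero, such that $h(P)=\sum m(\rho)\max_P\rho$.

(c) Call $L$ \emph{tidy} if equality holds in (a) for all $P$. Tidy elements are closed under sums, intersections and the action of $\Lambda$. Every nonempty subset of $\cL$ closed under these operations contains a tidy element.

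(d) In setting (i), let $L$ be tidy. Then $H_\rho(j)/H_\rho(j')$ has length $m(\rho)(j-j')$, and for $\emptyset\ne P'\subset P$ the natural map
$$L(P)/L(P')\to\bigoplus_{m(\rho)>0}H_\rho(\max\nolimits_P\rho)/H_\rho(\max\nolimits_{P'}\rho)$$
is an isomorphism.
\end{proposition}

We call $\rho$ a \emph{root} of $B$ at $S$ if its \emph{mass} $m(\rho)$ is positive.

\subsection{Holonomic bimodules}
Let $A_j$ and $B_j$ be spanned by the monomials with exponents in $[-j,j]^d$. Call a $B$-$A$-bimodule $M$ \emph{holonomic} if it has an exhaustive filtration with $B_iM_jA_i\subset M_{i+j}$ and $\dim_\C M_j=O(j^d)$. Sub-bimodules inherit this property.

\begin{lemma}\label{holonomic}
There is $f\in D^*$ such that $M=BfA$ is holonomic.
\end{lemma}

\begin{proof}
Let $I$ be a finitely generated graded torsion-free module of rank one over a quantum polynomial ring in $r+1$ variables, and define $\deg I$ as in (iii). If $I_0\ne0$, then $I$ contains the ring, so $\deg I\geq0$. We claim that then $\dim_\C I_0\leq\binom{\deg I+r}{r}$. This is clear for $r=0$. In general we may replace $I$ by its double dual. Then, for a variable $z$, the module $I/Iz$ is torsion-free of the same rank and degree over a ring in $r$ variables. The claim follows by induction from $\dim_\C I_0=\sum_{j\geq0}\dim_\C(I/Iz)_{-j}$.

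Take a tidy $L$ in setting (iii) and a nonzero $f\tau^i\in L$. The module $B_jL$ has degree $O(j)$. Up to a monomial factor on the right, $B_jfA_j$ lies in its graded component of index $i+2dj$. So $\dim_\C B_jfA_j=O(j^d)$.
\end{proof}

We fix this $M$. By Proposition \ref{tidy}(c) it contains a tidy ideal.

\begin{lemma}\label{tor}
Let $M'$ be a holonomic bimodule and $X$ a finitely generated $B$-module of dimension $s$. Then finitely generated $A$-submodules of $\Tor_i^B(X,M')$ have dimension $\leq s$.
\end{lemma}

\begin{proof}
The space $Y=X\otimes_\C M'$ has a filtration of growth $O(j^{s+d})$. Let $y_1,\dots,y_d$ be basic monomials of $B$, and let $z_1,\dots,z_d$ be monomials dual to them for the form. The operators $\eta_i:\xi\otimes g\mapsto\xi y_i^{-1}\otimes y_ig$ commute, and $\Tor^B(X,M')$ is the Koszul homology of the $\eta_i-1$ on $Y$. The operator $\zeta_i=1\otimes z_i$ $q$-commutes with $\eta_i$ and commutes with the other $\eta$'s.

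Let $K=\ker(\eta_1-1)$. The spaces $\zeta_1^i(K\cap Y_j)$, $0\leq i\leq j$, belong to different eigenvalues of $\eta_1$ and lie in $Y_{O(j)}$. So $K$ has growth $O(j^{s+d-1})$. For any $j'\geq j$, the image of $Y_j$ in the cokernel of $\eta_1-1$ has dimension at most
$$\dim_\C Y_{j'}-\dim_\C Y_{j'-1}+\dim_\C(K\cap Y_{j'-1}).$$
For a suitable $j'\in[j,2j]$ this is also $O(j^{s+d-1})$. The kernel and the cokernel carry the actions of $A$ and of $\eta_i,\zeta_i$ for $i\geq2$. After $d$ such steps we reach $A$-modules of growth $O(j^s)$, and the Koszul homology is a finite extension of their subquotients.
\end{proof}

\begin{proposition}\label{noroots}
If $B$ has no roots at $S$, then $S\in\Div(B)$. This holds in particular if some ideal is stable in $\cC_S$ under the monomials of $B$.
\end{proposition}

\begin{proof}
Take a tidy $L\subset M$. Since $h=0$, the holonomic bimodule $BL$ equals $L$ in $\cC_S$. Let $F_i(X)$ be the image of $\Tor_i^B(X,BL)$ in $\cC_S$. By Lemma \ref{tor} all $F_i$ kill modules of dimension $\leq d-2$.

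We show by descending induction that $F_i$ kills finitely generated torsion modules for $i\geq1$. It is enough to treat a module $X$ of dimension $d-1$ whose proper quotients have smaller dimension. A nonzero element of $\Ext^1(X,B)=\Hom(X,D/B)$ is injective, so $X$ embeds in some $B/fB$. Now $F_i(B/fB)=0$, since $f$ is injective on $BL$, and $F_{i+1}$ kills the cokernel of the embedding. So $F_i(X)=0$.

It follows that $F_0(J)=JL$ for every ideal $J$ of $B$, and that $J\mapsto JL$ preserves sums and intersections. This map is onto the ideals of $A$. Indeed, the sum of all $fL$ contained in $A$ is a nonzero two-sided ideal, so $A=\sum f_iL$ for finitely many $f_i\in D$. Hence every subobject of $F_0(B/J)$ comes from a submodule of $B/J$.

So $F_0$ takes each divisor of $B$ to $0$ or to $S$. Suppose that it takes two different divisors $T_1,T_2$ to $S$. The object $T_1\oplus T_2$ is a quotient of $B$ with four subobjects, while $S\oplus S$ has more. This is impossible. Finally, for $f\in B$ the number $S(f)$ is the length of $F_0(B/fB)$, and it is not always zero. So $S=T$ for the unique divisor $T$ of $B$ with $F_0(T)\neq0$.
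\end{proof}

\begin{lemma}\label{eigen}
Let $L$ be tidy, $\rho$ a root, and $u$ a primitive monomial of $B$ with $\rho(u)=0$.

(a) If $\rho\neq\pm\pair u\cdot$, then $u$ has no eigenvalue on $H_\rho(j)/H_\rho(j')$.

(b) If $\rho=\pair u\cdot$ and $L\subset M$, then $u$ has an eigenvalue on $H_\rho(0)/H_\rho(-1)$.
\end{lemma}

\begin{proof}
(a) Some monomial in $\ker\rho$ does not commute with $u$. It acts invertibly, so one eigenvalue would give infinitely many. This contradicts finite length.

(b) Form the quotient $X=H_\rho(0)/H_\rho(-1)$ in the category of modules. It is a finitely generated module over $\C[u^{\pm1}]\otimes A'$, where $A'$ is a standard quantum torus in $2d-2$ variables. Its dimension is at most $d-1$. Indeed, let $\rho(z)=1$. If elements of $M_j\cap H_\rho(0)$ are independent in $X$, then their products with $1,z,\dots,z^j$ are independent in $M_{O(j)}$.

Suppose that $u$ has no eigenvalue in $\cC_S$. Then the $\C[u]$-torsion of $X$ vanishes in $\cC_S$, while $X$ does not. So $X\otimes_{\C[u]}\C(u)$ is a nonzero module over $\C(u)\otimes A'$ of dimension at most $d-2$. This contradicts Bernstein's inequality, whose proof we recall. From a nonzero element of $A'_j$ one gets a monomial as a linear combination of its conjugates by monomials of degree $O(j)$. So for any nonzero filtered module $Y$ the space $A'_j$ embeds in $\Hom(Y_{O(j)},Y_{O(j)})$, and $Y$ has dimension at least $d-1$.
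\end{proof}

\subsection{Generic members of pencils}
For a non-scalar monomial $t$ of $B$ define the \emph{excess}
$$e(t)=S(1+t)+h(\{0,t\}).$$
For a tidy $L$ it is the length of $(L+tL)/(1+t)L$.

\begin{lemma}\label{pencil}
$e(ct)=0$ for generic $c$.
\end{lemma}

\begin{proof}
Take $L$ tidy in setting (ii). The function $h$ of that setting is the sum of the functions $h$ for all divisors, so $L$ is tidy in $\cC_S$ too. Put $L^{(j)}=L+tL+\dots+t^jL$. The multiplicity of $S$ in $L^{(j+1)}/(t-c)L^{(j)}$ does not depend on $j$. We must show that it is zero for generic $c$.

Let $F\subset\C$ be a countable field over which $A$, $t$, $L$ and a module representing $S$ are defined. Let $c$ be transcendental over $F$, and put $K=F(c)$. The $A_K$-modules
$$(L_F^{(j+1)}\otimes K)/(t-c)(L_F^{(j)}\otimes K)$$
form a sequence of surjections, which stabilizes. Its limit is $X=F(t)L_F\subset D$, with $c$ acting as left multiplication by $t$.

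Suppose that $S$ occurs in $X\otimes_K\C$. Then this module has a subquotient of dimension $d-1$ which is torsion over $A_F$. Finitely many generators of that subquotient generate an $A_K$-module of dimension at least $d-1$. Since $X\otimes_K\C$ is a direct sum of copies of $X$, the module $X$ itself has a subquotient $X_1/X_2$ of dimension $d-1$ which is torsion over $A_F$.

As $X$ is torsion-free over $A_F$, we have $X_2\neq0$, and so $L'_F=L_F\cap X_2\ne0$. The image $Q_j$ of $L_F^{(j)}$ in $X/X_2$ is a quotient of $L^{(j)}_F/L_F'^{(j)}$. By Proposition \ref{tidy}(a) the length of $L^{(j)}/L'^{(j)}$ in $\cC$ is at most that of $L/L'$. So for large $j$ the modules $Q_j\subset Q_{j+1}$ have the same multiplicity in dimension $d-1$. The map $t-c:Q_j\otimes_F K\to Q_{j+1}\otimes_F K$ is injective, since $c$ is transcendental. So its cokernel has dimension $\leq d-2$. But this cokernel maps onto $X/X_2$, a contradiction.
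\end{proof}

\section{Geometry of an automorphism}

\subsection{Chains under a mutation}

\begin{lemma}\label{chains}
Let $w$ be a primitive monomial of a chart $B$, and let $B'=\mu_w(B)$. Then $\Div(B')\setminus\{\delta^1_w\}=\Div(B)\setminus\{\delta_w^0\}$ and $\cD(B')=\cD(B)$.
\end{lemma}

\begin{proof}
The chart $\mu_{w^{-1}}(B')$ is conjugate to $B$, so it is enough to prove the inclusions $\supset$.

A divisor $T\neq T_w$ of $B$ takes the value $0$ on all $1+q^iw$. So the monomials of $B'$ stabilize the ideal $B$ in $\cC_T$, and $T\in\Div(B')$ by Proposition \ref{noroots}. The divisors $\delta_w^k$, $k\in\Z$, are only renumbered. It remains to treat $\delta_u^k$ with $k\geq1$ and $u\notin w^{\pm1}q^{\Z}$.

Let $\pair uw=0$. We have seen that $T_u$ is a divisor of $B'$, and its value on $1+u$ is $1$. So $T_u=T_u\circ\mu_w^{-1}$. Since $\mu_u$ and $\mu_w$ commute, $\delta_u^k$ is the same for $B$ and $B'$.

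Let $\pair uw\ne0$. Choose $w'=w^{\pm1}$ with $\pair u{w'}<0$, and let $\sigma=\sigma_{1+w'}$, formed with respect to $w$. Then $\sigma(B)=B'$. Put $\theta=1+u$ and $C=\mu_u^k(B)$. The monomials of $C$ are generated by $u^\perp$ and $\theta^kz$, where $z\in B^*$ and $\pair uz=1$. Let $C_-$ be the part of $C$ of negative degree for $\pair u\cdot$, and let $\cU_i$ be the group generated by the monoid $1+C_-\theta^i$. Then
$$\cU_i\subset\cU_{i-1},\qquad\theta\,\cU_i\,\theta^{-1}\subset\cU_{i-1}\qquad(i\geq1).$$
By Lemma \ref{binomial}(b), $\cU_0$ stabilizes the ideal $C$ at the divisor $\delta_u^k$.

Since $z^{-1}=(\theta^kz)^{-1}\theta^k$, we have $w'\in C_-\theta^k$. So for each monomial $v$ of $B$ we have $\sigma(v)=a^{\pm1}v$ with $a\in1+C_-\theta^k$. In particular $\sigma(\theta)$ equals $\theta+(a-1)u$ or $a^{-1}(\theta+a-1)$. In both cases $\sigma(\theta)\in\cU_{k-1}\theta$. Therefore
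$$\sigma(\theta^kz)\in(\cU_{k-1}\theta)^k\,\cU_k\,z\subset\cU_0\,\theta^kz .$$
So all monomials of $\sigma(C)$ stabilize $C$ at $\delta_u^k$. By Proposition \ref{noroots}, $\delta_u^k$ is a divisor of $\sigma(C)$. Its value on $\sigma(\theta)$ is $1$, so it is the exceptional divisor $\delta^k_{\sigma(u)}$ of $B'$.
\end{proof}

\subsection{Masses under a mutation}
We return to two charts $A,B$ and a divisor $S$ of $A$. The monomials of a chart $\sigma(B)$ are indexed as $\sigma(y^p)$.

\begin{lemma}\label{genmut}
Let $w$ be a primitive monomial of $B$ with $e(w)=0$. Then the function $h'$ of the chart $\mu_w(B)$ satisfies
$$h'(P)=h\big(P\cup\{p+\pair wpw:p\in P\}\big)\qquad\text{if }\pair w\cdot\geq0\text{ on }P.$$
The two charts have the same total mass. An ideal which is tidy for $B$ is tidy for $\mu_w(B)$, and if $\rho(w)<0$, it gives the same $H_\rho(j)$ for both charts.
\end{lemma}

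\begin{proof}
The elements $1+q^iw$ are conjugate to each other, so $(1+q^iw)L=L+wL$ for every tidy $L$. Hence $\mu_w(y^p)L=L(\{p,p+\pair wpw\})$ when $\pair wp\geq0$. This gives the formula and the tidiness, because any $P$ can be translated into this half-space. The formula says that the masses are transported by the bijection $\rho\mapsto\rho+\max(0,\rho(w))\pair w\cdot$.

For $\pair wp<0$ we have $\mu_w(y^p)L\subset y^pL\subset\C[w]\mu_w(y^p)L$. So for every $p$, each of $y^pL$ and $\mu_w(y^p)L$ lies in the other multiplied by $\C[w]$. This gives the last claim.
\end{proof}

Let $L$ be tidy, and let $u$ be a primitive monomial such that $\psi=\pair u\cdot$ is a root. The eigenvalues of $u$ on $H_\psi(j)/H_\psi(j-1)$ form a finite set, which is multiplied by $q$ when $j$ increases by one. So the length of the cokernel of $1+u$ on $H_\psi(j)/H_\psi(-j')$ is constant for large $j,j'$. Denote it by $\beta(u)$.

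\begin{lemma}\label{special}
Let $r=\frac{1+u}{1+cu}$ with $c$ generic. The function $h''$ of the chart $\sigma_r(B)$ is
$$h''(P)=h(P)-\beta(u)\max\nolimits_P\psi+\big(e(u)-\beta(u)\big)\max\nolimits_P(-\psi).$$
\end{lemma}

\begin{proof}
Take $c\notin q^{\Z}$ with $e(cu)=0$. Let $O\subset\C(u)$ be the ring of functions on $\mathbf P^1$ with poles only in $-c^{-1}q^{\Z}$. It is generated by the $(1+cq^iu)^{-1}$, so it preserves every tidy ideal. The elements $r_i=r(q^{-i}u)$ generate distinct maximal ideals of $O$, and $S(r_i)=e(u)$.

Both sides of the formula are additive in $P$, so we may translate $P$ and assume that $\psi\geq0$ on it. Let $a$ and $b$ be the minimum and the maximum of $\psi$ on $P$. We need the length of
$$Z=L(P^N)\Big/\sum_{p\in P^N}r_0r_1\cdots r_{\psi(p)-1}\,y^pL .$$
It is killed by $r_0\cdots r_{Nb-1}$, so it is the direct sum of the objects
$$Z/r_iZ=L(P^N)/\big(r_iL(P^N)+L(P_i)\big),\qquad P_i=\{p\in P^N:\psi(p)\leq i\},$$
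for $0\leq i<Nb$, where $L(\emptyset)=0$. Each has length at most $e(u)$, with equality for $i<Na$.

For $i\geq Na$ decompose $L(P^N)/L(P_i)$ by Proposition \ref{tidy}(d). The summand of $-\psi$ is zero. On the summand of a root $\rho\neq\pm\psi$ the element $r_i$ is invertible: if $\rho(u)\ne0$, then $u$ or $u^{-1}$ acts nilpotently, and if $\rho(u)=0$ we use Lemma \ref{eigen}(a). There remains the summand of $\psi$. We have $r_i=z^irz^{-i}$ with $\psi(z)=1$. So the cokernel of $r_i$ on this summand has length $\beta(u)$, unless $i$ is within a bounded distance of $\psi(P^N)$. Hence $Z$ has length $Na\,e(u)+N(b-a)\beta(u)+O(1)$, which gives the formula.
\end{proof}

Thus $\sigma_r$ removes mass at $\psi$, but it may create mass at $-\psi$. We avoid this by first making a generic mutation in a transverse direction.

\begin{proposition}\label{descent}
If $B$ has a root at $S$, then there is a chart $B_2$ with $\cD(B_2)=\cD(B)$ and with smaller total mass at $S$.
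\end{proposition}

\begin{proof}
Let $\psi$ be a root and let $L\subset M$ be tidy. By unimodularity $\psi=\pair u\cdot$ for a primitive monomial $u$ of $B$. By Lemma \ref{eigen}(b) we can scale $u$ so that $-1$ is one of its eigenvalues. Then $\beta=\beta(u)>0$. Put $e=e(u)$.

Let $w$ be a monomial with $\psi(w)=-1$ and a generic coefficient, so that $e(w)=0$. Put
$$B_1=\mu_w(B),\qquad u_1=\mu_w(u)=(1+w)u,\qquad v=wu.$$
By Lemma \ref{genmut} the chart $B_1$ has the same total mass and the same $H_\psi(j)$ as $B$. We claim that in $B_1$
\begin{equation}\label{key}
\beta(u_1)=e(u_1)=\beta .
\end{equation}

There is a power series $\Psi$ with $\Psi(0)=1$ and $\Psi(w)=(1+w)\Psi(q^{-1}w)$. It acts on $H_\psi(j)/H_\psi(-j')$, where $w$ is nilpotent, and it conjugates $u$ to $u_1$. So $\beta(u_1)=\beta$.

To find the excess, write
$$1+u_1=1+u+v=\big(1+\mu_u(v)\big)(1+u).$$
Let $h^\mu$ be the function of the chart $\mu_u(B)$. The coefficient of $v$ is generic, so $S(1+\mu_u(v))=-h^\mu(\{0,v\})$ by Lemma \ref{pencil}. The chart $\mu_u(B)$ is the mutation at $cu$ of the chart of Lemma \ref{special}, and $cu$ has excess zero there. Apply Lemma \ref{genmut} to the sets $\{0,-v\}$ and $\{-v\}$, subtract, and use Lemma \ref{special}:
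$$h^\mu(\{0,v\})=h''(\{0,u,v\})-h''(\{0,u\})=h(\{0,u,v\})+e-\beta-h(\{0,u\}).$$
Since $S(1+u)=e-h(\{0,u\})$, we get $S(1+u_1)=\beta-h(\{0,u,v\})$. By Lemma \ref{genmut} the function of $B_1$ takes the value $h(\{0,u,v\})$ on $\{0,u_1\}$. This proves \eqref{key}.

Now apply Lemma \ref{special} to $B_1$ and $u_1$, and call the new chart $B_2$. By \eqref{key} the mass at $\psi$ drops by $\beta$, and the other masses do not change. We have used only mutations and their inverses, so $\cD(B_2)=\cD(B)$ by Lemma \ref{chains}.
\end{proof}

\subsection{Proof of parts (1) and (2)}
Let $A,B$ be any charts and $S\in\Div(A)$. Repeating Proposition \ref{descent}, we reach a chart with no roots at $S$. By Proposition \ref{noroots}, $S$ is a divisor of that chart. So $\Div(A)\subset\cD(B)$. Every element of $\cD(A)$ is a divisor of some chart, so $\cD(A)\subset\cD(B)$. By symmetry $\cD$ does not depend on the chart.

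Only finitely many divisors of $A$ occur in the modules $(A+y_i^{\pm1}A)/A$, where $y_1,\dots,y_d$ are basic monomials of $B$. All the others belong to $\Div(B)$ by Proposition \ref{noroots}. This and the symmetric statement prove (1).

For (2), suppose that $\Div(A)=\Div(B)$. We must show that $B$ is conjugate to $A$. For $n=1$ the argument below is related to the computation of the Picard group of $A$ in \cite{BRT}.

For $S\in\Div(B)$ and a primitive monomial $t$ of $B$ we have $S(1+ct)=0$ for generic $c$. By Lemma \ref{pencil}, $h(\{0,t\})=0$ at every $S$, and hence also in setting (ii). So a tidy ideal $L$ is stable in $\cC$ under $B^*$. Let $\bar L$ be the set of $g\in D$ for which $(gA+L)/L$ has dimension $\leq d-2$. It is a module, stable under $B^*$. If $fL\subset A$, then $f\bar L\subset A$.

Fix $0\ne g_0\in\bar L$ and such an $f\ne0$. For $t\in B^*$ the function $v(f)+Nv(t)+v(g_0)$ is concave for all $N\in\Z$, so $v(t)$ is linear. Fix $\lt=\lt_\rho$ as in Lemma \ref{trop}; then $v(t)=v(\lt t)$. The operators $g\mapsto t\,g\,(\lt t)^{-1}$ define an action of the abelian group $B^*/\C^*$ on the space
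$$\{g\in\bar L: v(g)\geq v(g_0)\}.$$
This space is nonzero, and it is finite-dimensional because $f\bar L\subset A$. For a common eigenvector $g$ we have $g^{-1}tg\in\C^*\lt t$ for all $t\in B^*$. So $g^{-1}Bg=A$, which proves (2).

\section{Presentation in the Picard group}

\subsection{The lattice $V$}
Let $\widetilde V$ be the group of families of integers $(n_E)_{E\in\cD}$ which vanish on almost all exceptional divisors and satisfy
$$\sum_E n_E\,E(f)=0\qquad\text{for all }f\in D^*.$$
These sums are finite. By part (1) the group $\widetilde V$ does not depend on the chart, so $\Out(D)$ acts on it. To identify it with $V$ we need the elements without zeros and poles.

\begin{lemma}\label{units}
If $\dv f=0$, then there is a monomial $t$ with $E(f)=E(t)$ for all $E\in\cD$.
\end{lemma}

\begin{proof}
First we show that $\lambda=v(f)$ is linear. By \eqref{product}, $\sum_{i=0}^d\lambda(\rho_i)=0$ for every basis. Take the bases in an open cone such that $\lambda$ is linear on this cone and on its negative. We find that $\lambda$ is odd, and so $\lambda(\rho_1+\dots+\rho_d)=\lambda(\rho_1)+\dots+\lambda(\rho_d)$ for every basis. Dividing $f$ by a monomial, we make $\lambda$ vanish on one basis. The bases on which it vanishes are stable under permutations, sign changes and $\rho_1\mapsto\rho_1+\dots+\rho_d$, and hence under $\rho_1\mapsto\rho_1+2\rho_2$. So they contain an orbit of the congruence subgroup of level $2$. Their vectors have dense directions, and $\lambda=0$.

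Let $u$ be primitive and $j=\delta_u^1(f)$. By Lemma \ref{chains}, the element $f(1+u)^{-j}$ has zero divisor in the chart $\mu_u(A)$. So its function $v$ in that chart is linear. By Lemma \ref{trop} this function is $-j\min(0,\rho(u))$, and therefore $j=0$. Thus $f$ has zero divisor in $\mu_u(A)$ as well, and by induction $\delta_u^k(f)=0$ for all $k\geq1$.
\end{proof}

\begin{proposition}
Keeping only the exceptional coordinates is an isomorphism $\widetilde V\to V$.
\end{proposition}

\begin{proof}
Evaluating on monomials shows that the image lies in $V$. Conversely, an element of $V$ is a homomorphism $D^*\to\Z$ which kills the monomials. By Lemma \ref{units} it factors through $\dv$. As $\dv$ is onto, the element extends uniquely to a family in $\widetilde V$.
\end{proof}

\subsection{Proof of part (3)}
We first note that for a fixed $f\in D^*$ and a primitive monomial $u$ with a generic coefficient,
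\begin{equation}\label{limit}
\delta_u^1(f)=v_{-\pair u\cdot}(f).
\end{equation}
Both sides are homomorphisms and they agree on monomials. So we may take $f\in A$ with top component $f_0$ of degree $0$ for $\pair u\cdot$. Then $f\in\mu_u(A)$, and Lemma \ref{binomial}(b) in that chart gives $0\leq\delta^1_u(f)\leq\delta_u^1(f_0)=T_u(f_0)$. The last number is zero for a generic coefficient.

Next, let $E=\delta_u^k$ be exceptional and let $E'\ne E$ be any element of $\cD$. We claim that $n_E\neq n_{E'}$ for some element of $\widetilde V$. If $E'$ is exceptional, take $\delta_u^k-\delta_{cu}^k$ with $c$ generic. If $E'\in\Div(A)$, choose $f$ with $\dv f=E'$ and choose $\rho_0,\dots,\rho_d$ as in \eqref{product}. Take $\sum_i\delta^1_{u_i}$, where $\pair{u_i}\cdot=-\rho_i$ and the coefficients of the $u_i$ are generic. Then $n_E=0$, while \eqref{limit} and \eqref{product} give
$$n_{E'}=-\sum_i v_{\rho_i}(f)=\mult(E')>0.$$

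So an automorphism acting trivially on $\widetilde V$ fixes every exceptional divisor. It therefore preserves $\Div(A)$, and by (2) we may suppose that it is monomial. Since it fixes $\delta^1_u$, it multiplies each primitive monomial $u$ by a power of $q$. By unimodularity it is conjugation by a monomial. This proves (3).

Elements of $\cD$ factor through the abelianization of $D^*$, so the Corollary follows as well.

\subsection{Cluster mutations}
Let us write the change of coordinates on $V$ from the chart $A$ to $\mu_w(A)$. The divisor $T_w$ becomes the exceptional divisor $\delta^1_{w^{-1}}$, and each term $\delta_u^k$ contributes $-\delta_u^k(1+w)$ to its coefficient. With $u'=\sigma(u)$ as in the proof of Lemma \ref{chains}, and $u'=u$ if $\pair uw=0$, we get
\begin{align*}
\delta_u^k&\mapsto\delta_{u'}^k+k\max(0,\pair uw)\,\delta^1_{w^{-1}}\qquad(u\notin w^{\pm1}q^{\Z}),\\
\delta_w^k&\mapsto\delta_w^{k-1}-\delta^1_{w^{-1}},\\
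\delta_{w^{-1}}^k&\mapsto\delta_{w^{-1}}^{k+1}-\delta^1_{w^{-1}},
\end{align*}
where the term $\delta_w^0$ is omitted. For $n=1$ these are, up to orientation, Usnich's formulas in his basis $p_{ku}$ \cite{U}.

\section{Appendix. Tidy ideals}

We prove Proposition \ref{tidy}. Its model is the theorem of \cite{W2} on commuting automorphisms of totally disconnected groups. Below $kP$ is the sum of $k$ copies of $P$. Call a nonempty subset of $\cL$ \emph{closed} if it is stable under sums, intersections and $\Lambda$.

\subsection*{Proof of (a)}
The function $f_P(L)=\deg L(P)-\deg L$ is $\Lambda$-invariant and bounded below. It satisfies
$$f_P(L+L')+f_P(L\cap L')\leq f_P(L)+f_P(L').$$
So the elements of a closed set at which $f_P$ takes its minimum $h$ form a closed set. In particular they are stable under $L\mapsto L(Q)$. For such an element $L$ we have $\deg L(kP)=\deg L+kh$.

If $k\geq N|P|$, then $P^N+kP=(N+k)P$ by the pigeonhole principle. Apply the previous equality to both $L$ and $L(P^N)$. We get
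$$\deg L(P^N)=\deg L+Nh.$$
If $L$ is replaced by any other element of $\cL$, the left side changes by an amount bounded independently of $N$. So $h$ is the limit in (a), and it is the same for all closed sets. This proves (a).

Say that $L$ is tidy for $P$ if $f_P(L)=h(P)$. By successive minimization, every closed set contains elements tidy for any finite collection of sets $P$.

\subsection*{Proof of (b)}
An element tidy for $P$, $Q$ and $P+Q$ shows that $h(P+Q)=h(P)+h(Q)$. Also $h$ increases with $P$. If $P'\subset P$ have the same convex hull, then $(k+1)P=P'+kP$ for large $k$, so $h(P)=h(P')$.

Hence $h(P)$ depends only on the support function $\rho\mapsto\max_P\rho$. Differences of support functions are exactly the integral piecewise linear functions on $\Lambda^*$. So $h$ extends to a homomorphism from the group of these functions to $\Z$, which is nonnegative on nonnegative functions.

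Let $\Sigma$ be a complete unimodular fan refining the coordinate orthants. For a primitive generator $\rho$ of a ray of $\Sigma$, let $\phi_\rho$ be the function which is linear on the cones, equals $1$ at $\rho$ and vanishes on the other rays. Put $m_\Sigma(\rho)=h(\phi_\rho)\geq0$. Then $h(\phi)=\sum m_\Sigma(\rho)\phi(\rho)$ for every $\phi$ linear on the cones of $\Sigma$. Taking for $\phi$ the $\ell^1$-norm, we see that there are only finitely many possible functions $m_\Sigma$. One of them occurs for a cofinal family of fans, and it is the required $m$. Evaluating on the $\phi_\rho$ shows that it is unique.

\subsection*{Proof of (c)}
Only the existence is left to prove. Let $\Sigma$ be a projective unimodular fan whose rays include the roots. Choose a support function $\phi$, linear on its cones and so strictly convex that every $\phi+\phi_\rho$ is convex. Let $Q\subset Q_\rho$ be the sets of lattice points of the polytopes of $\phi$ and $\phi+\phi_\rho$.

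Consider the elements of our closed set which are tidy for $Q$ and all $Q_\rho$. On them the operators $[Q]:L\mapsto L(Q)$, $[Q_\rho]$ and $y^p$ commute, preserve sums and shift degrees by constants. So they reflect inclusions and are injective. A vector $p$, viewed as a function on $\Lambda^*$, equals $\sum\rho(p)\phi_\rho$. So, after the negative powers are cleared, the two sides of
\begin{equation}\label{cox}
y^p=\prod_\rho\big([Q_\rho]\,[Q]^{-1}\big)^{\rho(p)}
\end{equation}
are given by two finite sets with the same convex hull. They agree on elements tidy for these two sets and their union. We impose these finitely many conditions for $p$ in a basis of $\Lambda$. On the resulting closed set, \eqref{cox} holds for all $p$, as an identity in the group of fractions of the monoid of operators.

Let $L$ be in this set and let $P$ be arbitrary. Translate $P$ so that $0\in P$, and put $n_\rho=\max_P\rho\geq0$ and $N=\sum n_\rho$. By \eqref{cox} and the inclusions $Q\subset Q_\rho$, we have $L(P+NQ)\subset L(\sum n_\rho Q_\rho)$. Comparing degrees gives
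$$f_P(L)\leq\sum n_\rho\big(h(Q_\rho)-h(Q)\big)=\sum n_\rho\, m(\rho)=h(P).$$

\subsection*{Proof of (d)}
Let $n(P)$ be the vector of the numbers $\max_P\rho$ over all roots $\rho$. The degree of $L(P)$ is an affine function of $n(P)$. So $n(P_1)\leq n(P_2)$ implies $L(P_1)\subset L(P_2)$. For the same reason,
\begin{equation}\label{meet}
L(P_1)\cap L(P_2)=L(P_3)\qquad\text{if }n(P_3)=\min\big(n(P_1),n(P_2)\big).
\end{equation}

Fix $\rho$ and put $j=\max_P\rho$, $j'=\max_{P'}\rho$. Let $W_\rho\supset P'$ be a finite subset of the half-space $\rho\leq j'$, so large that $\max_{W_\rho}\rho'\geq\max_P\rho'$ for all roots $\rho'\neq\rho$. The object $L(W_\rho\cup P)/L(W_\rho)$ has length $m(\rho)(j-j')$. When $W_\rho$ grows, the maps between these objects are onto, so they are isomorphisms. Their limit is $H_\rho(j)/H_\rho(j')$. This gives the length.

It also shows that the kernel of the map in (d) is $K/L(P')$, where $K$ is the intersection of $L(P)$ with the $L(W_\rho)$ for all roots. Take a polytope which has every root as an outer normal of a facet, and let $\Delta$ be the set of lattice points of a large multiple of it. Moving the facets by bounded amounts, we see that every integer vector between $n(P'+\Delta)$ and $n(P+\Delta)$ has the form $n(P_3)$. So repeated use of \eqref{meet} gives
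$$K(\Delta)\subset L(P+\Delta)\cap\bigcap_\rho L(W_\rho+\Delta)=L(P'+\Delta).$$
Since $K$ is tidy, it follows that $\deg K\leq\deg L(P')$, and so $K=L(P')$. The map in (d) is thus injective, and its source and target have the same length. \qed

\end{document}
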